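\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\gr}{\mathrm{gr}}

\title{The strong Macdonald theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the rational cohomology of the arc group $G[[z]]$ with coefficients in the functions on $\g[[z]]$, for $GL_n$ in every characteristic and for simple groups in very good characteristic. It is free on explicit classes of degrees $0$ and $1$. Over the complex numbers, this is the form of the strong Macdonald conjecture which Fishel, Grojnowski and Teleman proved by Hodge theory. Our proof is algebraic.
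\end{abstract}
\maketitle
\sloppy

Let $G$ be a reductive group with Lie algebra $\g$, over an algebraically closed field $k$ of characteristic $p\ge 0$. If $k=\C$, the cohomology of $\g$ is an exterior algebra. The strong Macdonald conjecture of Hanlon \cite{Ha} and Feigin \cite{Fe} asserts that the same holds for $\g[z]/z^m$, with generators in prescribed bidegrees. It was proved by Fishel, Grojnowski and Teleman \cite{FGT}. They deduce it from its untruncated form, which computes the cohomology of the arc group $JG=G[[z]]$ with coefficients in the functions on $J\g=\g[[z]]$. This computation is also the basis of the work of Frenkel and Teleman \cite{FT} on affine Lie algebras at the critical level.

It is natural to ask for this cohomology when $p>0$. The argument of \cite{FGT} uses Hermitian metrics and the positivity of Laplacians. Reduction modulo $p$ determines a given graded piece for almost all $p$, but there are infinitely many pieces, so it settles the question for no fixed $p$. The invariants were studied by Arakawa, Topley and Villarreal \cite{ATV}. We know of no computation of the higher cohomology in positive characteristic, even for $SL_2$.

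Our main result is such a computation. Assume that
\begin{equation}\tag{$*$}
\text{$G=GL_n$, or $G$ is simple and simply connected and $p$ is very good.}
\end{equation}
(Very good means zero, or good and prime to $n+1$ in type $A_n$.) Then $k[\g]^G$ is a polynomial algebra on homogeneous generators $P_1,\dots,P_\ell$, whose degrees $d_1,\dots,d_\ell$ do not depend on $p$. For $x\in J\g$ and $g\in JG$ we write $g'=dg/dz$ and
$$P_i(x)=\sum_{j\ge0}P_{i,j}(x)\,z^j,\qquad
\langle dP_i(x),g^{-1}g'\rangle=\sum_{j\ge0}E_{i,j}(g,x)\,z^j .$$
The $P_{i,j}$ are invariant functions and the $E_{i,j}$ are $1$-cocycles.

\begin{Theorem}\label{thm-main}
Under assumption $(*)$, the rational cohomology algebra of $JG$ with coefficients in $k[J\g]$ is the tensor product of a polynomial algebra and an exterior algebra:
$$H^*(JG,k[J\g])=k[P_{i,j}]\otimes\Lambda(E_{i,j}),\qquad 1\le i\le\ell,\quad j\ge0 .$$
\end{Theorem}

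Theorem \ref{thm-group} gives the analogous result for the conjugation action of $JG$ on itself. It needs no restriction on $p$ outside type $G_2$.

We draw two consequences. Rescaling $z$ defines a grading on all the objects above, which we call the \emph{energy}. For $m\ge1$, let $\Lambda_m$ be the exterior algebra with one generator of degree $2d_i-1$ and energy $m(d_i-1)+j$ for each $1\le i\le\ell$ and $0<j<m$. Let $H^*(\g[z]/z^m,G)$ be the hypercohomology of $G$ with coefficients in the Chevalley--Eilenberg complex of $z\g[z]/z^m\g[z]$. For $p=0$ this is the usual relative Lie algebra cohomology.

\begin{Corollary}\label{cor-trunc}
Assume $(*)$.
\begin{enumerate}
\item If $p=0$ or $p>\binom m2\dim G$, then $H^*(\g[z]/z^m,G)\simeq\Lambda_m$ as bigraded algebras.
\item If $p>0$, the rational cohomology of the algebraic group $G(k[z]/z^m)$ agrees with $\Lambda_m$, as a bigraded vector space, in energies less than $p$.
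\end{enumerate}
\end{Corollary}

For $p=0$, part (1) is the conjecture of Hanlon and Feigin. The range in (2) cannot be enlarged in general: for $G=GL_1$ and $m=2$, the Frobenius map of the additive group is an extra class of energy $p$. We do not compute the cohomology of the truncated groups beyond this range.

\begin{Corollary}\label{cor-vacuum}
Let $G$ be simple and simply connected, with $p$ very good. Let $\V$ be the vacuum module at the critical level, with its Poincar\'e--Birkhoff--Witt filtration. Then
$$\gr\,H^*(JG,\V)\simeq k[P_{i,j}]\otimes\Lambda(E_{i,j}).$$
\end{Corollary}

Over $\C$ this is due to \cite{FT}, and we use that case. In degree zero it is the Feigin--Frenkel theorem, modular versions of which were obtained under stronger assumptions on $p$ in \cite{ATV} and by Dhillon and Losev \cite{DL}.

The paper is organized as follows. In section \ref{sec-red} we check that our classes are independent by restricting them to a torus, and we reduce theorem \ref{thm-main} to theorem \ref{thm-group}. The advantage of the second statement is that its coefficients $k[JG]$ form a coalgebra, so that the cohomology can be read as Hochschild homology. For $GL_n$ itself, this way of treating conjugation modules is the bifunctor cohomology of Franjou and Friedlander \cite{FF}.

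In section \ref{sec-filt} we filter $k[JG]$ by analogues of Donkin's generalized Schur coalgebras \cite{Do}, and we show that each layer is governed by a polynomial algebra $A_\lambda$. In characteristic zero this is the Peter--Weyl theorem of Feigin, Khoroshkin and Makedonskyi \cite{FKM}; see also \cite{Kh}. We obtain it in characteristic $p$ by counting dimensions, using theorems of Chari and Ion \cite{CI} and of Bianchi, Macedo and Moura \cite{BMM}.

Section \ref{sec-proof} contains the proof of theorem \ref{thm-group}. The key point is that the cohomology of each layer is dual to the differential forms on $\mathrm{Spec}\,A_\lambda$. This is an instance of the localization property of Hochschild homology \cite{Ke}. The upper bound which results is exactly the number of classes already constructed. The corollaries are proved in section \ref{sec-cor}.

\tableofcontents

\section{Reduction to a computation on the group}\label{sec-red}

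If $X$ is an affine variety, its arc scheme is given by $JX(R)=X(R[[z]])$. For $f\in k[X]$, the coefficient of $z^j$ in $f(x(z))$ is a function of energy $j$ on $JX$. For a closed subscheme $Z\subset X$, we denote by $JX|_Z$ the scheme of arcs with $x(0)\in Z$. Recall that $JX=X\times_YJY$ when $X\to Y$ is \'etale. We have $JG=K\rtimes G$, where $k[K]$ is a polynomial algebra with $\dim G$ generators in each positive energy.

\subsection{The group version and its cocycles}
We shall work with connected reductive groups satisfying the following assumption, which is weaker than $(*)$:
\begin{equation}\tag{$**$}
\begin{gathered}
\text{the derived group of $G$ is simply connected,}\\
\text{and $p\ne2,3$ if it has a factor of type $G_2$.}
\end{gathered}
\end{equation}
Let $T$ be a maximal torus, of dimension $\ell$, let $B=TU$ and $TU^-$ be opposite Borel subgroups, and let $\alpha_1,\dots,\alpha_r$ be the simple roots. The coroots $\eta_i=\alpha_i^\vee$ extend to a basis $\eta_1,\dots,\eta_\ell$ of the cocharacter lattice. Let $\varpi_1,\dots,\varpi_\ell$ be the dual basis. Let $\rho_i$ be the representation of $G$ on the Weyl module $V(\varpi_i)$, and put $f_i=\mathrm{tr}\,\rho_i$. Then
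$$k[G]^G=k[f_1,\dots,f_r,f_{r+1}^{\pm1},\dots,f_\ell^{\pm1}].$$

Let $X$ be $G$ or $\g$, with the adjoint action. To an equivariant morphism $\theta:X\to\g^*$ we attach the series
$$c_\theta(g,x)=\langle\theta(x),g^{-1}g'\rangle\in k[JG\times JX][[z]].$$
Since $(gh)^{-1}(gh)'=\mathrm{Ad}(h^{-1})(g^{-1}g')+h^{-1}h'$, we have
$$c_\theta(gh,x)=c_\theta(g,h\cdot x)+c_\theta(h,x).$$
So the coefficient of $z^j$ in $c_\theta$ defines a class of energy $j+1$ in $H^1(JG,k[JX])$. These are group versions of the Lie algebra cocycles of \cite{Fe,FGT}.

For $X=\g$ and $\theta=dP_i$ we get the classes $E_{i,j}$. For $X=G$, let $\theta_i$ be the left trivialization of $df_i$, that is,
\begin{equation}\label{eq-theta}
\langle\theta_i(x),\xi\rangle=\mathrm{tr}\big(\rho_i(x)\,d\rho_i(\xi)\big).
\end{equation}
We denote by $f_{i,j}$ and $e_{i,j}$ the coefficients of $z^j$ in $f_i(x(z))$ and in $c_{\theta_i}$. By a \emph{monomial} we mean a product of powers of the $f_{i,j}$ and of distinct $e_{i,j}$, taken in a fixed order. Negative powers of $f_{i,0}$ are allowed for $i>r$. Monomials in the $P_{i,j}$ and $E_{i,j}$ are defined in the same way, without negative powers.

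\begin{Theorem}\label{thm-group}
Assume $(**)$, and let $JG$ act on itself by conjugation. Then
$$H^*(JG,k[JG])=k[f_{i,j}][f_{r+1,0}^{-1},\dots,f_{\ell,0}^{-1}]\otimes\Lambda(e_{i,j}),\qquad 1\le i\le\ell,\quad j\ge0 .$$
\end{Theorem}

\subsection{Restriction to the torus}\label{subsec-torus}
Let $T_+$ be the kernel of $JT\to T$. The $\eta_i$ identify it with a product of $\ell$ copies of the group $1+zk[[z]]$. The coordinate ring of the latter group is the Hopf algebra of symmetric functions, which is its own graded dual. Hence the graded dual of $k[T_+]$ is a polynomial algebra
$$D=k[a_{i,n}\;:\;1\le i\le\ell,\ n\ge1],$$
where $a_{i,n}$ has degree $n$ and $\sum_na_{i,n}u^n$ is evaluation at $\eta_i(1-uz)$. (Up to sign, the $a_{i,n}$ are the elementary symmetric functions.)

It follows that $H^*(JT,k)=\mathrm{Ext}^*_D(k,k)$ is the exterior algebra on $H^1(JT,k)$, and that this space has dimension $\ell$ in each positive energy. A basis is given by the coefficients $y_{b,j}$ of the series $\langle d\varpi_b,g^{-1}g'\rangle$. Indeed they are additive functions of $g$, and $y_{b,j}$ takes the value $-\delta_{ib}u^{j+1}$ on $\eta_i(1-uz)$.

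\begin{Lemma}\label{lm-indep}
Let $X=G$ under assumption $(**)$, or $X=\g$ under assumption $(*)$. The monomials are linearly independent in $H^*(JG,k[JX])$. If they span it, then theorem \ref{thm-group}, respectively theorem \ref{thm-main}, holds.
\end{Lemma}

\begin{proof}
Let $Y$ be $T$ or $\ft$. We use the notation $f_i$, $e_{i,j}$ in both cases. Consider the restriction map
$$H^*(JG,k[JX])\to H^*(JT,k[JY])=k[JY]\otimes\Lambda(y_{b,j}).$$
The map $(f_1,\dots,f_\ell):Y\to\mathbb{A}^\ell$ is generically \'etale, since it induces the quotient by the Weyl group. So the $f_{i,j}$ are algebraically independent on $JY$. Let $(\theta_{ib})$ be the matrix of the differentials of the $f_i|_Y$ in the basis $(d\varpi_b)$, and let $\delta\ne0$ be its determinant. After restriction we have
$$\sum_je_{i,j}z^j=\sum_b\theta_{ib}(x(z))\sum_jy_{b,j}z^j .$$
The matrix $(\theta_{ib}(x(z)))$ becomes invertible when $\delta(x(0))$ is inverted. For each $N$, the $e_{i,j}$ with $j\le N$ are then related to the $y_{b,j}$ with $j\le N$ by an invertible change of basis. Thus the products of distinct $e_{i,j}$ are independent over $k[JY]$, which proves the first claim.

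If the monomials span, the restriction map is injective. So the $e_{i,j}$ anticommute and have square zero, even for $p=2$. This gives the second claim.
\end{proof}

\subsection{Proof of theorem \ref{thm-main} assuming theorem \ref{thm-group}}
Assume $(*)$. Let $\mathcal U\subset G$ and $\mathcal N\subset\g$ be the unipotent and nilpotent varieties. We use three standard facts.
\begin{enumerate}
\item The quotient map $f:G\to\mathrm{Spec}\,k[G]^G$ is flat, its scheme-theoretic fibre over $f(1)$ is $\mathcal U$, and the $df_i$ are independent at regular elements \cite{St}.
\item The algebra $k[\g]$ is graded free over $R=k[\g]^G$, the $P_i$ generate the ideal of $\mathcal N$, and the $dP_i$ are independent at regular nilpotent elements \cite[\S7]{J2}.
\item There is an equivariant morphism $\varphi:G\to\g$ which is \'etale at $1$ and restricts to an isomorphism $\mathcal U\simeq\mathcal N$ \cite[9.3]{BR}. For $GL_n$, take $\varphi(x)=x-1$.
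\end{enumerate}

By theorem \ref{thm-group}, $H^*(JG,k[JG])$ is free over $k[G]^G$. Dividing successively by the terms of the regular sequence $f_{i,0}-f_i(1)$, we obtain
\begin{equation}\label{eq-fibre}
H^*(JG,k[JG|_{\mathcal U}])=Q\otimes\Lambda(e_{i,j}),\qquad Q=k[f_{i,j}\,:\,j\ge1].
\end{equation}
The \'etale locus of $\varphi$ is an open neighbourhood of $1$ which is stable under conjugation, so it contains $\mathcal U$. Hence $\varphi$ induces a $JG$-equivariant isomorphism $JG|_{\mathcal U}\simeq J\g|_{\mathcal N}$.

\begin{Lemma}\label{lm-fibre}
The monomials in the $P_{i,j}$ with $j\ge1$ and the $E_{i,j}$ with $j\ge0$ form a basis of $H^*(JG,k[J\g|_{\mathcal N}])$.
\end{Lemma}

\begin{proof}
We compare these classes with the generators in \eqref{eq-fibre}. Let $u$ be regular unipotent, so that $\varphi(u)$ is regular nilpotent. The invariant functions $P_i\circ\varphi$ have independent differentials at $u$. So they are \'etale coordinates on $\mathrm{Spec}\,k[G]^G$ at $f(1)$. Therefore the $P_{i,j}$ with $j\ge1$ pull back to polynomial generators of $Q$.

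At a regular semisimple element $x$, an equivariant morphism $G\to\g^*$ takes a value fixed by the maximal torus containing $x$. These fixed vectors form a space of dimension $\ell$, with basis the $\theta_b(x)$. Hence
$$dP_i\circ\varphi=\sum_b\gamma_{ib}\,\theta_b$$
for unique invariant rational functions $\gamma_{ib}$ on $G$. They are regular at $u$, because the $\theta_b(u)$ are independent. Their matrix is invertible at $u$, because the $dP_i(\varphi(u))$ are independent. Invariant rational functions come from $\mathrm{Spec}\,k[G]^G$, and by flatness of $f$ the $\gamma_{ib}$ are regular at $f(1)$. On $JG|_{\mathcal U}$, the series $c_{dP_i\circ\varphi}$ are thus obtained from the series $c_{\theta_b}$ by a matrix in $GL_\ell(Q[[z]])$. So the $E_{i,j}$ pull back to a basis of the free $Q$-module spanned by the $e_{i,j}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-main}]
Grade $k[J\g]$ by polynomial degree, and let $R$ act through $x\mapsto x(0)$. The cochain complex of $JG$ with coefficients in $k[J\g]$ is a complex of graded free $R$-modules, in nonnegative polynomial degrees. Let $F$ be the free $R$-module on the monomials of lemma \ref{lm-fibre}, with zero differential. Our cocycles define a chain map from $F$ to the cochain complex. By the lemma, its cone is acyclic modulo the augmentation ideal $R_+$. The filtration of the cone by powers of $R_+$ has acyclic layers, and it is finite in each polynomial degree. So the cone is acyclic and the monomials span. We conclude by lemma \ref{lm-indep}.
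\end{proof}

\section{Filtering the coordinate ring of the arc group}\label{sec-filt}

In this section and the next one we assume $(**)$. We write $\dim_q$ for graded dimensions, and we compare power series coefficientwise. Duals of graded spaces are graded duals, placed in nonnegative degrees.

\subsection{Truncated coalgebras}
A finite set $\Pi$ of dominant weights is \emph{saturated} if it contains all the dominant weights below each of its elements. A $JG$-module \emph{belongs to} $\Pi$ if all its dominant $T$-weights lie in $\Pi$.

\begin{Definition}
We let $C_\Pi$ be the largest submodule of $k[JG]$, for right translations, which belongs to $\Pi$. Equivalently, $C_\Pi$ is the span of the matrix coefficients of the modules belonging to $\Pi$. We let $S_\Pi$ be its graded dual.
\end{Definition}

The $C_\Pi$ are subcoalgebras with union $k[JG]$. They are graded, because rescaling $z$ fixes $T$. As a $G$-module, each graded piece of $k[JG]$ is a finite sum of copies of $k[G]$. The largest submodule of $k[G]$ belonging to $\Pi$ is finite dimensional \cite{Do}. So $S_\Pi$ is a graded algebra which is finite dimensional in each degree. Its finite dimensional graded modules are the finite dimensional graded $JG$-modules belonging to $\Pi$, with the convention that $z^j\g$ raises degrees by $j$.

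Let $\lambda=\sum m_i\varpi_i$ be a maximal element of $\Pi$, and put $\Pi'=\Pi\smallsetminus\{\lambda\}$ and $S=S_\Pi$. Let $\varepsilon\in S$ be the linear form sending a function to the coefficient of $\lambda$ in its restriction to $T$. It is an idempotent of degree $0$, which acts on a module $M$ as the projection onto the weight space $M_\lambda$. A module belonging to $\Pi$ belongs to $\Pi'$ exactly when it is killed by $\varepsilon$. Thus
\begin{equation}\label{eq-quot}
S/S\varepsilon S=S_{\Pi'},\qquad S\varepsilon S=(C_\Pi/C_{\Pi'})^* .
\end{equation}

Put $n_i=m_i$ for $i\le r$ and $n_i=\infty$ for $i>r$. We define a quotient of $D$ by
$$A_\lambda=D/(a_{i,n}\,:\,n>n_i)=k[a_{i,n}\,:\,1\le n\le n_i].$$
Its graded dimension is $1/(q)_\lambda$, where $(q)_\lambda=\prod_i(q)_{n_i}$ and $(q)_N=\prod_{n=1}^N(1-q^n)$.

\begin{Lemma}\label{lm-corner}
The action of $T_+$ induces a surjection of algebras $A_\lambda\to\varepsilon S\varepsilon$.
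\end{Lemma}

\begin{proof}
Let $M$ belong to $\Pi$. No weight of $M$ is greater than $\lambda$. So $JU$ fixes $M_\lambda$, and the projection $\varepsilon:M\to M_\lambda$ is $JU^-$-invariant. The big cell $JU^-\times JT\times JU$ is open and dense in the integral scheme $JG$. Therefore a matrix coefficient of $g\mapsto\varepsilon g\varepsilon$ is determined by its restriction to $JT$, and hence by its restriction to $T_+$. Dually, the algebra map $D\to\varepsilon S\varepsilon$, $a\mapsto a\varepsilon$, is onto.

Let $i\le r$ and $\alpha=\alpha_i$. The root subgroups satisfy
$$x_\alpha(-z)\,x_{-\alpha}(u)=x_{-\alpha}\Big(\frac{u}{1-uz}\Big)\,\alpha^\vee(1-uz)\,x_\alpha\Big(\frac{-z}{1-uz}\Big).$$
For $v\in M_\lambda$ this gives $\alpha^\vee(1-uz)v=\varepsilon\,x_\alpha(-z)x_{-\alpha}(u)v$. The right hand side has degree at most $m_i$ in $u$, because $\lambda-n\alpha$ is not a weight of $M$ for $n>m_i$. So $a_{i,n}\varepsilon=0$ for $n>m_i$.
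\end{proof}

\subsection{Recollections on local Weyl modules}
Let $\lambda$ be dominant. Call a finite dimensional graded $JG$-module \emph{local of highest weight} $\lambda$ if it is generated by a vector of degree $0$ on which $JB$ acts by the character $JB\to T\xrightarrow{\lambda}\mathbb{G}_m$. In characteristic zero all such modules are quotients of a single one, the graded local Weyl module. We denote it by $L_\lambda$, and we reserve this notation for characteristic zero. We write $[\,\cdot:\cdot\,]_q$ for graded multiplicities of $G$-modules.

We need two known results. The first is the numerical form of BGG reciprocity for current algebras.

\begin{Theorem}[Chari--Ion \cite{CI}]\label{thm-CI}
In characteristic zero, for all dominant weights $\mu$ and $\nu$,
$$[\,U(z\g[z])\otimes V(\nu):V(\mu)\,]_q=\sum_\lambda\frac{[L_\lambda:V(\mu)]_q\,[L_\lambda:V(\nu)]_q}{(q)_\lambda}\,.$$
\end{Theorem}

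In \cite{CI}, the projective module on the left is filtered by global Weyl modules, with multiplicities $[L_\lambda:V(\nu)]_q$. The global Weyl module has character $\mathrm{ch}\,L_\lambda/(q)_\lambda$. The result is stated there for simple $\g$. Both sides are multiplicative under direct sums of Lie algebras, and a central line contributes $1/(q)_\infty$ to each.

\begin{Theorem}[Bianchi--Macedo--Moura \cite{BMM}]\label{thm-BMM}
Under assumption $(**)$, a local module $M$ of highest weight $\lambda$ satisfies $\dim_qM\le\dim_qL_\lambda$.
\end{Theorem}

Let us explain how this is read off from \cite{BMM}. For simple $\g$, that paper shows that the graded local Weyl module of the hyperalgebra of $\g[z]$ has a graded character independent of $k$. (We exclude $p=2,3$ in type $G_2$ only in order to quote this.) The hyperalgebra is generated by the divided powers of the root vectors of $\g[z]$, and it acts on $M$. For $G$ simple and simply connected, the root subgroups generate each $G(k[z]/z^N)$. So the generator of $M$ also generates it over the hyperalgebra. This vector has weight $\lambda$ and lies in a finite dimensional $G$-module. It is killed by the $a_{i,n}$ and by the divided powers of positive root vectors. So it satisfies the defining relations of the local Weyl module. For general $G$, the module $M$ is a quotient of the tensor product of the local Weyl modules of the simple factors.

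\subsection{The layers of the filtration}

\begin{Proposition}\label{prop-layers}
Let $\lambda$ be maximal in $\Pi$, and let $S$ and $\varepsilon$ be as above.
\begin{enumerate}
\item The map $A_\lambda\to\varepsilon S\varepsilon$ is an isomorphism.
\item The $A_\lambda$-modules $S\varepsilon$ and $\varepsilon S$ are free.
\item Multiplication $S\varepsilon\otimes_{A_\lambda}\varepsilon S\to S\varepsilon S$ is an isomorphism.
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $A=A_\lambda$, $W=S\varepsilon\otimes_Ak$ and $W'=k\otimes_A\varepsilon S$. The module $W$ is generated by $W_\lambda$, which is a line by lemma \ref{lm-corner}. So each truncation $W/W_{>N}$ is local of highest weight $\lambda$, and theorem \ref{thm-BMM} gives $\dim_qW\le\dim_qL_\lambda$. The Chevalley anti-involution of $G$ induces a graded anti-involution of $S$ fixing $\varepsilon$, so the same bound holds for $W'$.

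Lift $W$ and $W'$ to graded subspaces of $S\varepsilon$ and $\varepsilon S$ containing $\varepsilon$. By the graded Nakayama lemma, the maps $W\otimes A\to S\varepsilon$ and $A\otimes W'\to\varepsilon S$ are onto. We get surjections
\begin{equation}\label{eq-surj}
W\otimes A\otimes W'\twoheadrightarrow S\varepsilon\otimes_A\varepsilon S\twoheadrightarrow S\varepsilon S .
\end{equation}
It suffices to prove that the composite is injective. Indeed this gives (3), and restricting it to $\varepsilon\otimes A\otimes\varepsilon$, $W\otimes A\otimes\varepsilon$ and $\varepsilon\otimes A\otimes W'$ gives (1) and (2). By \eqref{eq-quot}, \eqref{eq-surj} and induction on $\Pi$, we have
\begin{equation}\label{eq-bound}
\dim_qC_\Pi\le\sum_{\mu\in\Pi}\frac{(\dim_qL_\mu)^2}{(q)_\mu}\,,
\end{equation}
and equality forces the injectivity we want. It remains to prove equality.

Suppose first that $p=0$. The lifts can be chosen $G$-stable. Then \eqref{eq-surj} shows that the graded multiplicity of the $G$-bimodule $V(\mu)\otimes V(\nu)^*$ in $S\varepsilon S$ is at most the term indexed by $\lambda$ in theorem \ref{thm-CI}. Enumerate the dominant weights so that all initial segments are saturated and $\Pi$ is one of them. This gives an exhaustive filtration of $k[JG]=k[K]\otimes k[G]$. By the Peter--Weyl theorem for $G$, the multiplicities of $V(\mu)\otimes V(\nu)^*$ in the duals of its layers add up to $[U(z\g[z])\otimes V(\nu):V(\mu)]_q$. This series has finite coefficients. By theorem \ref{thm-CI}, each of our upper bounds is therefore attained. So \eqref{eq-bound} is an equality.

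Now let $p>0$, and use the split form of $G$ over $\Z$. The ring $\Z[JG]$ is free as an abelian group. Let $C_\Z$ be its intersection with the subcoalgebra $C_\Pi$ of $\Q[JG]$. Then $C_\Z$ is a graded submodule of $\Z[JG]$ with torsion free quotient. Hence $C_\Z\otimes k$ is a submodule of $k[JG]$. It belongs to $\Pi$, and by the case $p=0$ its graded dimension is the right hand side of \eqref{eq-bound}. This proves equality over $k$.
\end{proof}

\begin{Corollary}\label{cor-epi}
Let $\Pi\subset\Sigma$ be saturated, and let $N$ be an $S_\Pi$-bimodule. The map $\HH_*(S_\Sigma,N)\to\HH_*(S_\Pi,N)$ on Hochschild homology is an isomorphism.
\end{Corollary}

\begin{proof}
We may assume that $\Pi$ is obtained from $\Sigma$ by removing one maximal element. Write $S=S_\Sigma$ and $\bar S=S_\Pi=S/I$, where $I=S\varepsilon S$. The ideal $I$ is idempotent, and by proposition \ref{prop-layers} it is projective as a left module. So $\mathrm{Tor}^S_1(\bar S,\bar S)=I/I^2=0$, and the higher Tor groups vanish too. Thus $\bar S\otimes^{\mathbf L}_S\bar S\simeq\bar S$, and
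$$S\otimes^{\mathbf L}_{S\otimes S^{\mathrm{op}}}N\simeq(\bar S\otimes^{\mathbf L}_S\bar S)\otimes^{\mathbf L}_{\bar S\otimes\bar S^{\mathrm{op}}}N\simeq\bar S\otimes^{\mathbf L}_{\bar S\otimes\bar S^{\mathrm{op}}}N.\qedhere$$
\end{proof}

\section{Proof of theorem \ref{thm-group}}\label{sec-proof}

Each $C_\Pi$ is stable under conjugation, and $H^*(JG,k[JG])$ is the colimit of the $H^*(JG,C_\Pi)$. We compute these groups. In Poincar\'e series, $t$ records the cohomological degree and $q$ the energy. For a dominant weight $\lambda$ we put
$$h_\lambda(t,q)=\prod_{i=1}^\ell\prod_{n=1}^{n_i}\frac{1+tq^n}{1-q^n}\,.$$

\subsubsection*{Step 1: passing to Hochschild homology}
Let $\lambda$ be maximal in $\Pi$. We keep the notation $\Pi'$, $S$, $\varepsilon$ of section \ref{sec-filt}, and we put $M=C_\Pi/C_{\Pi'}$.

\begin{Lemma}\label{lm-HH}
The space $H^n(JG,M)$ is the graded dual of $\HH_n(S,S\varepsilon S)$.
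\end{Lemma}

\begin{proof}
The space $M$ is a bicomodule over $k[JG]$. The cochain complex of $JG$ for the conjugation action on $M$ is isomorphic to the Hochschild complex $M\otimes k[JG]^{\otimes\bullet}$ of this bicomodule. This is the usual change of variables, which multiplies the argument of a function in $M$ by $g_1\cdots g_n$, and it preserves the energy. The latter complex is the union of its subcomplexes $M\otimes C_\Sigma^{\otimes\bullet}$, for $\Sigma\supset\Pi$ saturated. These are finite dimensional in each degree and energy. Their graded duals are the Hochschild chain complexes of the algebras $S_\Sigma$ with coefficients in $M^*=S\varepsilon S$. By corollary \ref{cor-epi}, the inclusion of $M\otimes C_\Pi^{\otimes\bullet}$ in each of them is a quasi-isomorphism.
\end{proof}

\subsubsection*{Step 2: the cohomology of a layer}

\begin{Lemma}\label{lm-layer}
The Poincar\'e series of $H^*(JG,C_\Pi/C_{\Pi'})$ is $h_\lambda(t,q)$.
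\end{Lemma}

\begin{proof}
Let $V$ be the span of the polynomial generators of $A=A_\lambda$. Tensor the Koszul resolution $A\otimes\Lambda^\bullet V\otimes A$ of the bimodule $A$ with $S\varepsilon$ on the left and with $\varepsilon S$ on the right. By proposition \ref{prop-layers}, we obtain a resolution
$$S\varepsilon\otimes\Lambda^\bullet V\otimes\varepsilon S\longrightarrow S\varepsilon S$$
by projective $S$-bimodules. So $\HH_*(S,S\varepsilon S)$ is the homology of
$$(\varepsilon S\otimes_SS\varepsilon)\otimes\Lambda^\bullet V=A\otimes\Lambda^\bullet V .$$
The differential is zero since $A$ is commutative. The Poincar\'e series of this space is $h_\lambda$, and we conclude by lemma \ref{lm-HH}.
\end{proof}

The long exact sequences in cohomology now show that the Poincar\'e series of $H^*(JG,C_\Pi)$ is at most $\sum_{\lambda\in\Pi}h_\lambda(t,q)$.

\subsubsection*{Step 3: counting monomials}
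Give $f_{i,j}$ and $e_{i,j}$ the multidegree $\varpi_i$. The multidegree of a monomial is then a dominant weight.

\begin{Lemma}\label{lm-count}
The generating series of the monomials of multidegree $\lambda$ is $h_\lambda(t,q)$. If $\lambda\in\Pi$, these monomials lie in the image of $H^*(JG,C_\Pi)\to H^*(JG,k[JG])$.
\end{Lemma}

\begin{proof}
Write $\lambda=\sum m_i\varpi_i$, and count separately for each $i$. If $i\le r$, we choose $b$ distinct factors $e_{i,j}$ and $m_i-b$ factors $f_{i,j}$. By the $q$-binomial theorem, this contributes
$$\sum_{b=0}^{m_i}\frac{t^b\,q^{b(b+1)/2}}{(q)_b\,(q)_{m_i-b}}=\prod_{n=1}^{m_i}\frac{1+tq^n}{1-q^n}\,.$$
If $i>r$, the exponent of $f_{i,0}$ is determined by the other factors, which are arbitrary. This contributes the same product taken over all $n\ge1$. The first claim follows.

The coefficients of the powers of $z$ in the entries of $\rho_i(x(z))$ are matrix coefficients of the $JG$-modules $V(\varpi_i)\otimes k[z]/z^N$. The weights of these modules are at most $\varpi_i$. By \eqref{eq-theta}, the cochains $f_{i,j}$ and $e_{i,j}$ take values in the span of these coefficients. For $i>r$, the function $f_{i,0}^{-1}$ is a character of $JG$ of weight $-\varpi_i$. A cup product of multidegree $\lambda$ therefore takes values in the coefficient space of a tensor product whose weights are at most $\lambda$. Such a module belongs to $\Pi$.
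\end{proof}

Lift the monomials whose multidegree lies in $\Pi$ to $H^*(JG,C_\Pi)$. The lifts are independent by lemma \ref{lm-indep}. By lemma \ref{lm-count}, their number in each degree and energy equals the finite upper bound of step 2. So they form a basis. Passing to the colimit, we see that the monomials span $H^*(JG,k[JG])$. By lemma \ref{lm-indep}, this proves theorem \ref{thm-group}, and with it theorem \ref{thm-main}.\qed

\section{Proof of the corollaries}\label{sec-cor}

\subsection{Truncated currents}
When $p=0$, the condition ``energy less than $p$'' is understood to be empty. Put $\fa=z\g[z]$ and $\fa_m=\fa/z^m\g[z]$. We write $\CE(\fa,M)=\Lambda(\fa^*)\otimes M$ for the Chevalley--Eilenberg complex, and $\mathbb H$ for hypercohomology.

\begin{Lemma}\label{lm-Lie}
Let $M$ be a $JG$-module, graded in nonnegative energies so that the coaction preserves the energy. In energies less than $p$,
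$$H^*(JG,M)\simeq\mathbb H^*(G,\CE(\fa,M)).$$
The same holds for $G(k[z]/z^m)$ and $\fa_m$.
\end{Lemma}

\begin{proof}
Let $M\to I^\bullet$ be the standard resolution. We have $I^n\simeq k[JG]\otimes V_n$, where $V_n$ is a trivial module in nonnegative energies. The complex $\CE(\fa,k[K])$ is the de Rham complex of the graded polynomial algebra $k[K]$. By Cartan's formula for the Euler vector field, it is exact in every energy which is nonzero in $k$. So the maps of complexes of $G$-modules
$$(I^\bullet)^K\longrightarrow\CE(\fa,I^\bullet)\longleftarrow\CE(\fa,M)$$
are quasi-isomorphisms in energies less than $p$. The $G$-modules $(I^n)^K\simeq k[G]\otimes V_n$ are injective, so the hypercohomology of the left hand complex is $H^*(JG,M)$. The truncated case is identical.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor-trunc}]
As in \cite{Fe,FGT}, we resolve $\fa_m$ by the differential graded Lie algebra $z^m\g[z]\to\fa$. Its cochain algebra is
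$$\mathcal E=\Lambda(\fa^*)\otimes k[J\g].$$
We view its elements as functions of an odd variable $\xi\in\fa$ and an even variable $x\in J\g$. The coordinates of the coefficient of $z^j$ in $x$ now have degree $2$ and energy $m+j$. The differential is $d_{\CE}+\partial$, where $\partial$ is the derivation with $\partial\xi=z^mx$ and $\partial x=0$. Since $\partial$ is a Koszul differential, filtering by the number of factors shows that $\CE(\fa_m,k)\to\mathcal E$ is a quasi-isomorphism.

Map $F=k[P_{i,j}]\otimes\Lambda(E_{i,j})$ to $\mathcal E^G$ by sending $E_{i,j}$ to the coefficient of $z^j$ in $\langle dP_i(x),\xi'\rangle$. The image is killed by $d_{\CE}$, by the infinitesimal form of the cocycle identity. Moreover
$$\partial\langle dP_i(x),\xi'\rangle=\langle dP_i(x),(z^mx)'\rangle=\sum_{j\ge0}(md_i+j)\,P_{i,j}\,z^{m+j-1}.$$
We thus have a map of differential algebras, if we give $F$ the differential
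\begin{equation}\label{eq-diff}
\partial E_{i,j}=0\quad(j\le m-2),\qquad\partial E_{i,m+j-1}=(md_i+j)P_{i,j}\quad(j\ge0).
\end{equation}

We claim that $H^*(F,\partial)\to\mathbb H^*(G,\mathcal E)$ is an isomorphism in energies less than $p$. Filtering by the degree in $x$ reduces this to the same claim for $F\to\mathbb H^*(G,\CE(\fa,k[J\g]))$. In this range the two sides have the same finite dimensions, by theorem \ref{thm-main} and lemma \ref{lm-Lie}. The map is injective by restriction to $T$, $z\ft[z]$ and $J\ft$, as in lemma \ref{lm-indep}. Indeed $y_{b,j}$ is replaced there by $j+1$ times a coordinate on $z^{j+1}\ft$, and only indices with $j+1<p$ occur. This proves the claim.

The integer $md_i+j$ in \eqref{eq-diff} is the energy of $P_{i,j}$. So in energies less than $p$, $H^*(F,\partial)$ is the exterior algebra on the $E_{i,j}$ with $j\le m-2$. These have degree $2d_i-1$ and energy $m(d_i-1)+j+1$. We have obtained an algebra map $\Lambda_m\to H^*(\g[z]/z^m,G)$ which is bijective in energies less than $p$. Part (2) follows from lemma \ref{lm-Lie}. Finally, since $\sum(2d_i-1)=\dim G$, both algebras vanish in energies greater than $\binom m2\dim G$. This gives part (1).
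\end{proof}

\subsection{The vacuum module}
Let $G$ be simple and simply connected, and let $p>0$ be very good. We work with the split form of $G$ over $O=\Z_{(p)}$. Let $\widehat\g$ be the central extension of $\g((z))$ defined by $-\frac12$ times the Killing form. The vacuum module $\V_O$ is induced from the rank one module on which $\g[[z]]$ acts by $0$ and the central element by $1$. The adjoint action of $JG$ on $\widehat\g$ induces an action on $\V_O$, which preserves the Poincar\'e--Birkhoff--Witt filtration $\V_O^{\le d}$. Since $p$ is very good, $\g$ has a perfect invariant form over $O$. The residue pairing then identifies $\gr\,\V_O$ with $O[J\g]$.

The result of Frenkel and Teleman \cite{FT} which we need says that over $\C$ every class is a symbol: the maps
\begin{equation}\label{eq-symbol}
H^*(JG,\V^{\le d})\longrightarrow H^*(JG,\gr^d\,\V)
\end{equation}
are surjective for all $d$.

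\begin{proof}[Proof of corollary \ref{cor-vacuum}]
In a fixed energy, $H^*(JG_O,\gr^d\,\V_O)$ is the hypercohomology of $G_O$ with coefficients in a bounded complex of finitely generated free $O$-modules, namely the normalized cochains of $K$. So it is finitely generated in each degree \cite[II.B]{J1}. By theorem \ref{thm-main}, the corresponding groups over $k$ and over $\C$ have equal dimensions. By the universal coefficient theorem, $H^*(JG_O,\gr^d\,\V_O)$ is therefore free, and its formation commutes with base change.

Suppose by induction that $H^*(JG_O,\V_O^{\le d-1})$ is free. The connecting map
$$H^*(JG_O,\gr^d\,\V_O)\to H^{*+1}(JG_O,\V_O^{\le d-1})$$
vanishes after tensoring with $\C$, hence it vanishes. So \eqref{eq-symbol} is surjective over $O$, and $H^*(JG_O,\V_O^{\le d})$ is free. Reducing modulo $p$, we find that \eqref{eq-symbol} is surjective over $k$ for all $d$. Thus $\gr\,H^*(JG,\V)\simeq H^*(JG,k[J\g])$, and theorem \ref{thm-main} finishes the proof.
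\end{proof}

\begin{thebibliography}{99}

\bibitem{ATV} T.~Arakawa, L.~Topley, J.~Villarreal, The centre of the modular affine vertex algebra, preprint (2023).

\bibitem{BR} P.~Bardsley, R.~W.~Richardson, \'Etale slices for algebraic transformation groups in characteristic $p$, Proc. London Math. Soc. (3) 51 (1985), 295--317.

\bibitem{BMM} A.~Bianchi, T.~Macedo, A.~Moura, On Demazure and local Weyl modules for affine hyperalgebras, Pacific J. Math. 274 (2015), 257--303.

\bibitem{CI} V.~Chari, B.~Ion, BGG reciprocity for current algebras, Compos. Math. 151 (2015), 1265--1287.

\bibitem{DL} G.~Dhillon, I.~Losev, Harish-Chandra center for affine Kac--Moody algebras in positive characteristic, preprint.

\bibitem{Do} S.~Donkin, On Schur algebras and related algebras I, J. Algebra 104 (1986), 310--328.

\bibitem{Fe} B.~Feigin, Differential operators on the moduli space of $G$-bundles over curves and Lie algebra cohomologies, in: Special functions (Okayama, 1990), Springer, Tokyo, 1991, 90--103.

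\bibitem{FKM} E.~Feigin, A.~Khoroshkin, I.~Makedonskyi, Peter--Weyl, Howe and Schur--Weyl theorems for current groups, preprint (2019).

\bibitem{FGT} S.~Fishel, I.~Grojnowski, C.~Teleman, The strong Macdonald conjecture and Hodge theory on the loop Grassmannian, Ann. of Math. (2) 168 (2008), 175--220.

\bibitem{FF} V.~Franjou, E.~Friedlander, Cohomology of bifunctors, Proc. London Math. Soc. (3) 97 (2008), 514--544.

\bibitem{FT} E.~Frenkel, C.~Teleman, Self-extensions of Verma modules and differential forms on opers, Compos. Math. 142 (2006), 477--500.

\bibitem{Ha} P.~Hanlon, Cyclic homology and the Macdonald conjectures, Invent. Math. 86 (1986), 131--159.

\bibitem{J1} J.~C.~Jantzen, Representations of algebraic groups, second edition, Amer. Math. Soc., Providence, RI, 2003.

\bibitem{J2} J.~C.~Jantzen, Nilpotent orbits in representation theory, in: Lie theory, Progr. Math. 228, Birkh\"auser, Boston, 2004, 1--211.

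\bibitem{Ke} B.~Keller, Invariance and localization for cyclic homology of DG algebras, J. Pure Appl. Algebra 123 (1998), 223--273.

\bibitem{Kh} A.~Khoroshkin, Highest weight categories and Macdonald polynomials, preprint (2013).

\bibitem{St} R.~Steinberg, Regular elements of semisimple algebraic groups, Publ. Math. Inst. Hautes \'Etudes Sci. 25 (1965), 49--80.

\end{thebibliography}
\end{document}
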